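\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{define}{Definition}
\newtheorem{reduction}{Preprocessing Rule}

\newcommand{\mincsp}{\textsc{MinCSP}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\problem}[3]{\begin{center}\fbox{\begin{minipage}{.9\textwidth}
\textsc{#1}\\[6pt]
\begin{tabular}{r p{.78\textwidth}}
\textit{Instance:} & #2\\ \textit{Goal:} & #3
\end{tabular}\end{minipage}}\end{center}}

\title{A Dichotomy for Approximate Constraint Deletion\\ using Linear Programming}
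\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\sc Almost 2-SAT}, and the graph deletion problems that reduce to it, can be attacked through linear programming (LP) relaxations. We determine how far this extends. For a finite set $\Gamma$ of relations on a finite domain, $\mincsp(\Gamma)$ asks for a cheapest set of constraints whose deletion makes a given instance satisfiable. We prove that, unless ${\rm P}={\rm NP}$, this problem has a polynomial time polylogarithmic approximation if and only if the core of $\Gamma$ has a near-unanimity polymorphism.

The algorithm is deterministic and rounds an LP relaxation. The best ratio previously known for these languages in general was polynomial in the size $n$ of the instance. For every other language we also exclude the ratio $2^{\log^{1-\varepsilon}n}$, unless NP has quasi-polynomial time algorithms. As applications, we obtain polylogarithmic approximations for deletion to list $H$-colorable graphs in all tractable cases of list $H$-coloring, and for two-variable linear equations modulo any fixed integer.

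{\bf Topics:} Approximation algorithms, Constraint satisfaction, Linear programming.
\end{abstract}

\section{Introduction and Motivation}

Lokshtanov, Narayanaswamy, Raman, Ramanujan and Saurabh~\cite{LNRRS} measured {\sc Vertex Cover} against its LP relaxation. From one algorithm they derived faster parameterized algorithms for a whole family of problems, including {\sc Above Guarantee Vertex Cover}, {\sc Odd Cycle Transversal} and {\sc Split Vertex Deletion}. All three can be expressed in the following member of the family.

\problem{Almost 2-SAT}{A formula whose clauses have at most two literals.}{Delete as few clauses as possible to make it satisfiable.}

For which other kinds of constraints does a tractable relaxation stay close to the number of deletions needed? To make this precise, fix a finite set $\Gamma$ of relations on a finite domain, called a \emph{language}. Throughout, $n$ is the number of variables plus the number of constraints.

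\problem{MinCSP($\Gamma$)}{Variables, and constraints $R(x_1,\dots,x_k)$ with $R\in\Gamma$, each with a cost in $\mathbb Q_{\ge0}\cup\{\infty\}$.}{Find an assignment minimizing the total cost of the violated constraints.}

Exact parameterized algorithms do not extend far. Some Boolean languages whose relations are conjunctions of 2-clauses already give W[1]-hard problems~\cite{KKPW}. What survives for those languages is a small multiplicative gap. {\sc Almost 2-SAT} has a polylogarithmic approximation by LP rounding~\cite{KPRT}, and an $O(\sqrt{\log n})$-approximation by semidefinite programming~\cite{ACMM}.

On the Boolean domain, the classification of Khanna, Sudan, Trevisan and Williamson~\cite{KSTW} shows that each problem either has a polylogarithmic approximation or is hard to approximate within $2^{\log^{1-\varepsilon}n}$. On larger domains, good ratios were known for special languages, such as permutation constraints~\cite{GT} and certain lattice-based languages~\cite{DKM}. Two general results pointed to \emph{near-unanimity} (NU) polymorphisms, which generalize the closure of 2-SAT solutions under majority vote. Dalmau, Krokhin and Manokaran~\cite{DKM} proved that a language with equality and all constants has no constant factor approximation without one, unless ${\rm P}={\rm NP}$. Dalmau, Kozik, Krokhin, Makarychev, Makarychev and Opr\v sal~\cite{DKKMMO} proved that with one, an instance in which an $\varepsilon$ fraction of the constraints must be violated can be solved violating an $O(\varepsilon^{1/c})$ fraction, where $c$ depends on $\Gamma$. For unit costs this is a ratio of $O(n^{1-1/c})$.

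\begin{table}[t]
\centering
\begin{tabular}{|l|c|c|}\hline
Core of $\Gamma$ & Previous bound & This paper\\ \hline\hline
has a majority polymorphism & $O(n^{1-1/c})$ \cite{DKKMMO} & $(\log n)^{O(1)}$\\ \hline
has an NU polymorphism & $O(n^{1-1/c})$ \cite{DKKMMO} & $(\log n)^{O(1)}$\\ \hline
has no NU polymorphism & no $O(1)$ \cite{DKM} & no $(\log n)^{O(1)}$, no $2^{\log^{1-\varepsilon}n}$\\ \hline
\end{tabular}
\caption{Approximation ratios over arbitrary finite domains. The assumptions for the lower bounds are stated in the text.}
\label{tab}
\end{table}

\medskip\noindent
{\bf Our Results and Methodology.} We prove the following dichotomy (Theorems~\ref{thm:alg} and~\ref{thm:hard}; see Table~\ref{tab}).
\begin{quote}
\emph{If the core of $\Gamma$ has an NU polymorphism, then $\mincsp(\Gamma)$ has a deterministic polynomial time $(\log n)^{O(1)}$-approximation. Otherwise, for every $c$, it is NP-hard to approximate within $(\log n)^c$.}
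\end{quote}

The algorithm is the main contribution. Its LP gives lengths to the constraints so that every certificate of unsatisfiability of bounded treewidth is long. For 2-SAT these certificates are cycles of implications, and region growing cuts them. Larger domains bring a new difficulty. An implication may hold only because some value is excluded by a short certificate, and many implications may share that certificate. Such sharing makes cut problems hard in general.

Our main structural lemma shows that an NU polymorphism limits the sharing. In a long chain of implications, each constraint of a certificate can either be dropped, or the chain can be rerouted to pass through it (Lemma~\ref{lem:lanes}). Hence a certificate matters for a cut only when its own constraints lie near that cut. The algorithm therefore lengthens each constraint in inverse proportion to its distance from the cuts. After this, every variable has either regained an excluded value or can be assigned for good, so a constant number of rounds suffices.

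Counting rounds through nested lists of values is an idea from~\cite{DK,BKW,DKKMMO}. We also use region growing~\cite{KPRT}, absorption and weak consistency~\cite{BK,Kozik,Brady}, minimal sets~\cite{HM} and factorization forests~\cite{Simon}. Our ratio depends on $n$ and its exponent depends on $\Gamma$. We do not improve the known bounds for {\sc Almost 2-SAT} itself.

\section{Preliminaries}

An operation is a \emph{polymorphism} of $\Gamma$ if, applied coordinatewise, it preserves every relation of $\Gamma$. The \emph{core} of $\Gamma$ is its restriction to a smallest image of a unary polymorphism. Every unary polymorphism of a core is an automorphism. An operation $f$ of arity $r+1\ge3$ is an \emph{NU operation} if it returns $a$ whenever at least $r$ of its arguments equal $a$. For $r=2$ it is a \emph{majority} operation.

Until the end of Section~\ref{sec:structure}, $f$ is a fixed NU operation of arity $r+1$ on a set $D$ of size $q$. A set or relation is \emph{invariant} if $f$ preserves it. Conjunctions and projections of invariant relations are invariant. Instances with invariant constraints of bounded arity can be solved in polynomial time~\cite{FV}. We compose binary relations from left to right, and write $A+P=\{b:(a,b)\in P\text{ for some }a\in A\}$.

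A \emph{system} has finitely many nodes $x$, each with an invariant domain $M_x\subseteq D$, and finitely many constraints. A constraint is an invariant relation on a tuple of nodes, which need not be distinct. A relation is \emph{subdirect} in a product if it is contained in the product and projects onto every factor. A \emph{network} is a system with nonempty domains in which every constraint is subdirect in the product of its domains.

An invariant subset $B$ of an invariant set or relation $A$ \emph{absorbs} $A$ if $f(a_1,\dots,a_{r+1})\in B$ whenever all $a_i$ lie in $A$ and at most one lies outside $B$. Every singleton subset of $A$ absorbs $A$. A \emph{tightening} of a system is obtained by a set of \emph{changes}. A change either replaces a constraint by a subrelation that absorbs it, or adds a unary constraint that absorbs the domain of its node. The next lemma is standard.

\begin{lemma}\label{lem:helly}
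If a tightening of a system is unsatisfiable, then some set of at most $r$ of its changes already makes the system unsatisfiable.
\end{lemma}
\begin{proof}
Take a minimal such set and suppose that it has more than $r$ changes. For $i\le r+1$, let $\alpha_i$ be a solution that respects all of them except possibly the $i$th. Then $f(\alpha_1,\dots,\alpha_{r+1})$ respects all of them, a contradiction.
\end{proof}

A \emph{cover} of a system $\cB$ is a system whose nodes are labelled by nodes of $\cB$ and inherit their domains, and whose constraints are copies of constraints of $\cB$, placed on nodes with the right labels. A constraint may be copied any number of times. A cover $H$ may have a tuple of \emph{terminals}, which are not necessarily distinct nodes. We write $\Rel(H)$ for the projection of its solutions to the terminals. Two covers with two terminals are \emph{concatenated} by identifying the second terminal of one with the equally labelled first terminal of the other.

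A \emph{tree} of $\cB$ is a cover whose node--constraint incidence multigraph is a tree. In a tree of a network, every value at every node extends to a solution. A \emph{walk} moves from node to node, each step using two positions of a constraint. Its \emph{relation} is the composition of the corresponding binary projections.

\section{An Algorithm for Languages with an NU Polymorphism}
\label{sec:alg}

We first normalize the instance and set up the LP. We then describe one round of the rounding and analyze the whole algorithm. The correctness of a round is proved in Section~\ref{sec:structure}.

\subsection{Preprocessing}

\begin{reduction}\label{r:core}
Replace $\Gamma$ by its core.
\end{reduction}
This preserves the optimum, since applying a unary polymorphism to an assignment violates no new constraint. Let $D_0$ be the domain of the core and let $\rho$ be the largest arity in $\Gamma$. Put $D=D_0^\rho$, with the NU polymorphism $f$ acting coordinatewise.

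\begin{reduction}
Let every variable range over $D$, with its first coordinate as its original value. Replace each constraint $R(x_1,\dots,x_k)$ by a new variable $v$ and a unary constraint, of the same cost, saying that the first $k$ coordinates of $v$ form a tuple of $R$. Add constraints of infinite cost saying that coordinate $i$ of $v$ equals the first coordinate of $x_i$.
\end{reduction}
We now have a system $I$ on a set $V$ of $n$ variables. Constraints of infinite cost are \emph{hard}, and all binary constraints are hard. Each $v\in V$ has one unary constraint $R_v$, of cost $w_v$. For an original variable we take $R_v=D$ and $w_v=0$.

\begin{reduction}\label{r:guess}
Guess the largest cost $w^*$ of a constraint violated by an optimal assignment, with $w^*=0$ if there is none. Make all more expensive constraints hard.
\end{reduction}
We try all guesses and keep the best result. For the right guess the optimum $\opt$, which we assume to be finite, is unchanged, and $w^*\le\opt$. We also assume that $n$ exceeds a suitable constant, since smaller instances can be solved by brute force.

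\subsection{The linear program}

The \emph{width} of a cover of $I$ is the treewidth of the graph formed by its binary constraints. Gluing two covers at one node does not increase the larger of their widths. Identifying two nodes of one cover increases its width by at most one.

For $z\colon V\to\mathbb Q_{\ge0}$, the \emph{length} $z(H)$ of a cover $H$ counts $z_v$ once for every copy of $R_v$ in $H$. Let $\psi$ be a partial assignment of $V$. A solution of $H$ \emph{respects} $\psi$ if every node whose label $v$ is assigned takes the value $\psi(v)$. We write $\Rel_\psi(H)$ for the projection of these solutions to the terminals. Since singletons are absorbing, $\Rel_\psi(H)$ absorbs $\Rel(H)$.

\begin{lemma}\label{lem:dp}
Fix $t\ge1$. Given $z$, $\psi$, a tuple of at most $r$ variables and a relation $R$, we can compute in polynomial time the least length of a cover $H$ of width at most $t$ with these terminal labels and with $\Rel_\psi(H)=R$. We can also compute how often such a shortest cover uses each $R_v$.
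\end{lemma}
\begin{proof}
A cover has width at most $t$ exactly when it can be built from single nodes and single constraints by the following operations, keeping at most $t+1$ nodes \emph{active}: glue two covers along equally labelled active nodes, or make a node inactive. The \emph{type} of a partial construction records the labels of its active nodes and terminals, which of these nodes coincide, and which assignments to them extend to solutions respecting $\psi$.

There are polynomially many types. The type of a result is determined by the operation and the types of its operands, and lengths add. So the least length of each type is found by Knuth's extension of Dijkstra's algorithm~\cite{Knuth}. A shortest construction need not repeat a type along a branch. Hence the numbers of copies have polynomially many bits.
\end{proof}

\problem{The cover relaxation}{The preprocessed system $I$.}{Minimize $\cost(x)=\sum_{v:\,w_v<\infty}w_vx_v$ subject to $x\ge0$, to $x_v=0$ whenever $R_v$ is hard, and to $x(H)\ge1$ for every unsatisfiable cover $H$ of width at most $q+2$.}

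An assignment of $I$ satisfies every cover that avoids the constraints it violates. So the LP value is at most $\opt$. Lemma~\ref{lem:dp} is a separation oracle, and the ellipsoid method solves the LP in polynomial time. A guess for which the LP is infeasible is discarded.

\begin{define}
A \emph{state} $(z,\psi,t)$ consists of nonnegative integer lengths $z$, equal to zero on hard constraints, a partial assignment $\psi$, and an integer $t\ge1$. It is \emph{feasible} if every cover of width at most $t$ and length less than $n$ has a solution respecting $\psi$.

The \emph{list} $M_v(z,t)$ is the intersection of the sets $\Rel(H)$ over all covers $H$ of width at most $t$ and length less than $n$ with one terminal, labelled $v$.
\end{define}
Lists are invariant and do not depend on $\psi$. They can only grow when lengths increase or $t$ decreases.

\subsection{Margins}

Fix a state $(z,\psi,t)$ with $t\ge2$. A \emph{literal} is a pair $(v,A)$ with $v\in V$ and $A\subseteq D$. Using covers of width at most $t-1$, define
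\begin{align*}
d\big((u,A),(v,B)\big)&=\min\{z(H): H\text{ has terminal labels }u,v\text{ and }A+\Rel(H)\subseteq B\},\\
h(v,A)&=\min\{z(H): H\text{ has terminal label }v\text{ and }\Rel_\psi(H)\subseteq A\}.
\end{align*}
The values are integers or $\infty$, and Lemma~\ref{lem:dp} computes them. Concatenation shows that $d$ satisfies the triangle inequality and that $h(\ell')\le h(\ell)+d(\ell,\ell')$.

Let $N$ be the constant, depending only on $q$ and $r$, that is fixed after Lemma~\ref{lem:shrink}. Put
\[
K=2^{q+1}N,\quad \Omega=2^{q+1}n,\quad \Lambda=\lceil\log_2\Omega\rceil,\quad
\sigma=\Big\lfloor\frac{n}{4(K+3)\Lambda^2}\Big\rfloor,\quad \delta_i=(rq+1)^i\sigma .
\]
Thus $\sigma=\Theta(n/\log^2n)$. As $n$ is large, $q\delta_{qN}<n$.

We will give each variable a \emph{margin} $\eta_v$. An ordered pair $(\ell,\ell')$ of literals, at variables $u$ and $v$, is \emph{safe} if $d(\ell,\ell')<\max(\eta_u,\eta_v)$. It is \emph{short} if $d(\ell,\ell')<\sigma$.

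\begin{lemma}\label{lem:margins}
In polynomial time we can compute margins $\eta_v\in[\frac12,\sigma]$ and numbers $\theta_0,\dots,\theta_{qN}$, with $q\delta_i<\theta_i<(q+1)\delta_i$, such that the following hold.
\begin{enumerate}
\item Suppose that all consecutive pairs of a cyclic sequence of literals are safe, except for at most $K$ short pairs. Then $d(\ell,\ell')<n$ for all members $\ell,\ell'$ of the sequence.
\item If $(\ell,\ell')$ is safe and $h(\ell)<\theta_i$, then $h(\ell')<\theta_i$.
\item $\sum_{v:\,w_v<\infty} w_vz_v/\eta_v=O\big((\log n)/\sigma\big)\cdot\cost(z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give the literal $(v,A)$ the volume $\mu(v,A)=1+nw_vz_v/\cost(z)$, omitting the second term if $R_v$ is hard or $\cost(z)=0$. The total volume is at most $\Omega$. We split sets $X$ of literals recursively, starting with the set of all literals.

If $d<n$ on all pairs in $X$, we stop. Otherwise take $\ell,\ell'\in X$ with $d(\ell,\ell')\ge n$. The sets $\{x\in X:d(\ell,x)<n/2\}$ and $\{x\in X:d(x,\ell')<n/2\}$ are disjoint, so one of them has volume at most $\mu(X)/2$. Let $g(x)$ be $d(\ell,x)$ or $d(x,\ell')$ accordingly. Put $b=(K+3)\sigma$ and $X_j=\{x\in X:g(x)\le jb\}$. Since $\mu(X_0)\ge1$ and $(1+1/\Lambda)^{\Lambda^2}\ge\Omega$, some $j<\Lambda^2$ satisfies
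\[
\mu(X_{j+1})\le(1+1/\Lambda)\,\mu(X_j).
\]
Also $\mu(X_{j+1})\le\mu(X)/2$, because $\Lambda^2b<n/2$. We recurse on $X_{j+1}$ and on $X\setminus X_j$. They overlap in the \emph{annulus} $X_{j+1}\setminus X_j$.

Let $\Phi(X)=\mu(X)(1+1/\Lambda)^{\log_2\mu(X)}$. The two inequalities above give $\Phi(X_{j+1})+\Phi(X\setminus X_j)\le\Phi(X)$. So the final sets have total volume at most $3\Omega$. It follows that there are $O(n)$ splits and that the annuli have total volume $O(n)$.

In each annulus we place the $K+1$ \emph{thresholds} $jb+i\sigma+\xi-\frac12$, for $1\le i\le K+1$, where $\xi\in\{1,\dots,\sigma\}$ is chosen for that annulus. We also put $\theta_i=q\delta_i+\xi-\frac12$, for one more such $\xi$. Let $\eta_v$ be the least of the following numbers:
\begin{itemize}
\item $\sigma$;
\item $|g(v,A)-\theta|$, for every annulus containing a literal $(v,A)$ and each of its thresholds $\theta$;
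\item $|h(v,A)-\theta_i|$, for all $A$ and $i$.
\end{itemize}
The reciprocal of each distance in this list has mean $O((\log n)/\sigma)$ over the choice of $\xi$. We choose every $\xi$ to minimize the sum of its reciprocals weighted by $\mu$. Now $1/\eta_v$ is at most the sum of the reciprocals of the listed numbers, and $w_vz_v\le\mu(v,A)\cost(z)/n$. This proves (3).

If $h(\ell)<\theta_i<h(\ell')$, then both values are within $d(\ell,\ell')$ of $\theta_i$. So both margins are at most $d(\ell,\ell')$, and the pair is not safe. This proves (2).

For (1), suppose that the sequence lies in a set $X$ that is split, but in neither of its two parts. Then $g$ crosses each of the $K+1$ thresholds in both directions along the sequence. Consider the upward crossings if $g=d(\ell,\cdot)$, and the downward crossings otherwise. A pair $(x,x')$ making such a crossing has $|g(x)-g(x')|\le d(x,x')<\sigma$. So it crosses only one threshold, and both literals lie in the annulus. As above, it is not safe. This gives $K+1$ unsafe pairs, a contradiction. Hence the sequence lies in a final set.
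\end{proof}

\subsection{A round}

A round is described in Figure~\ref{fig:round}. By Lemmas~\ref{lem:dp} and~\ref{lem:margins} it takes polynomial time. Note that $z'\ge z$.

\begin{figure}[ht]
\begin{center}\fbox{\begin{minipage}{.9\textwidth}
The input is a feasible state $(z,\psi,t)$ with $t\ge2$.
\begin{enumerate}
\item Compute margins by Lemma~\ref{lem:margins}.
\item Put $z'_v=\lceil 16(rq+1)\,n\,z_v/\eta_v\rceil$. Call a cover \emph{light} if it has width at most $t-1$ and $z'(H)<n$.
\item Call $v$ \emph{stable} if $M_v(z',t-1)=M_v(z,t)$.
\item Find an assignment $\varphi$ of the stable variables with the following property. For every light cover $H$ with between $1$ and $r$ terminals, all with stable labels, the values of $\varphi$ on these labels form a tuple of $\Rel_\psi(H)$.
\item Return $(z',\psi\cup\varphi,t-1)$.
\end{enumerate}
\end{minipage}}\end{center}
\caption{One round of the algorithm.}
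\label{fig:round}
\end{figure}

\begin{lemma}\label{lem:extend}
The assignment sought in Step 4 exists.
\end{lemma}
This lemma is proved in Section~\ref{sec:structure}.

\subsection{Analysis}

\begin{lemma}\label{lem:round}
A round returns a feasible state, and $\cost(z')=O(\log^3n)\cdot\cost(z)$.
\end{lemma}
\begin{proof}
The cost bound follows from Lemma~\ref{lem:margins}(3). A single node is a light cover, so $\varphi$ and $\psi$ agree where both are defined.

Let $H$ be light. It has a solution respecting $\psi$, because the input state is feasible. By Step 4, it has such a solution that also agrees with $\varphi$ on any given set of at most $r$ nodes with stable labels. By Lemma~\ref{lem:helly}, it has one that agrees with $\varphi$ on all of them.
\end{proof}

\begin{theorem}\label{thm:alg}
Suppose that the core of $\Gamma$ has domain $D_0$, largest arity $\rho$ and an NU polymorphism, and let $q=|D_0|^\rho$. Then $\mincsp(\Gamma)$ has a deterministic polynomial time $O(\log^{3q+3}n)$-approximation.
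\end{theorem}
\begin{proof}
Let $x$ be an optimal LP solution and put $z_v=\lceil nx_v\rceil$. The state $(z,\emptyset,q+2)$ is feasible, and $\cost(z)\le n\cost(x)+nw^*\le2n\opt$. Run $q+1$ rounds. The list of a variable can grow at most $q$ times, so every variable is stable in some round. The final state $(\hat z,\hat\psi,1)$ therefore assigns all variables.

Apply its feasibility to covers with a single constraint. We see that $\hat\psi$ satisfies all hard constraints, and violates $R_v$ only if $\hat z_v\ge n$. Its cost is thus at most $\cost(\hat z)/n$, which is $O(\log^{3q+3}n)\cdot\opt$ by Lemma~\ref{lem:round}.
\end{proof}

For unit costs, the same proof bounds the number of deletions by $O(\log^{3q+3}n)$ times one plus the LP value.

\section{Structural Lemmas and Correctness of a Round}
\label{sec:structure}

We prove Lemma~\ref{lem:extend} in three steps.
\begin{itemize}
\item We give a condition on the cycles of a network under which satisfiability can be tested on trees (Lemma~\ref{lem:balanced}).
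\item We show that a walk of any length can be replaced by a bounded number of single steps and of relations composed of safe pairs (Lemmas~\ref{lem:lanes} and~\ref{lem:walk}).
\item We use the margins to show that the resulting bounded networks meet the cycle condition (Lemma~\ref{lem:small}).
\end{itemize}

\subsection{Two algebraic lemmas}

\begin{define}
A network is \emph{balanced} if $A+P+P'=A$ implies $A+P=A$, for every node $x$, every $A\subseteq M_x$, and all relations $P,P'$ of closed walks at $x$.
\end{define}
This is one of the conditions defining the weak Prague instances of Barto and Kozik~\cite{BK}. The next lemma is in the spirit of the consistency theorems in~\cite{Kozik,Brady}. We prove the form that we need.

A family of nonempty sets $C_x\subseteq M_x$ is \emph{supported} in a system if every constraint, intersected with the corresponding product of the sets $C_x$, is subdirect in that product. In this case every tree of the system has a solution inside the family, with any prescribed value of the family at one node.

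\begin{lemma}\label{lem:balanced}
Let $\cB'$ be a tightening of a balanced network $\cB$. If every tree of $\cB'$ is satisfiable, then $\cB'$ is satisfiable.
\end{lemma}
\begin{proof}
The \emph{output} of a rooted tree is the set of values that its solutions give to the root. The output of a tightened tree of $\cB$ absorbs the output of the untightened tree, which is the whole domain of the root.

Intersect the outputs of all trees of $\cB'$ with root labelled $x$. By gluing finitely many trees at the root, we see that this intersection is itself an output. So it is nonempty and absorbs $M_x$. These sets form a supported family, as is seen by attaching the trees that attain them to a single constraint.

Now let $(C_x)$ be an inclusion-minimal family that is supported in $\cB'$ and in which each $C_x$ absorbs $M_x$. If all its sets are singletons, it is a solution. Suppose that $|C_x|\ge2$.

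Let $\cA$ consist of the nonempty proper subsets of $C_x$ that absorb $M_x$. It contains the singletons. For $A\in\cA$, an \emph{$A$-tree} is a tree of $\cB$ with root labelled $x$, tightened by any selection of the following changes: changes of $\cB'$, restrictions of nodes to their sets $C_y$, and restrictions of nodes labelled $x$ to $A$. The nodes restricted to $A$ are its \emph{inputs}. For $A,A'\in\cA$, write $A\to A'$ if $A'$ is the output of an $A$-tree. Substituting trees for inputs shows that $\to$ is transitive. Choose a strong component of $\to$ with no outgoing arc, and a largest set $A$ in it.

Some $A$-tree is unsatisfiable. Otherwise the second paragraph of this proof, applied to $\cB'$ restricted to $(C_y)$ and to $A$, would give a smaller family. Restrict all nodes of such a tree to $(C_y)$ and make its set of inputs minimal. At least one input remains, because $(C_y)$ is supported. Make it the root and drop its restriction to $A$. We get an $A$-tree $T$ whose output $A'$ is nonempty and disjoint from $A$. So $A'\in\cA$, and by the choice of $A$ some $A'$-tree $T'$ has output $A$.

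Build a tower with a large even number of layers. Layer $1$ is $T'$. At each input of layer $i$, replace the input restriction by a copy of $T$ if $i$ is odd, and of $T'$ if $i$ is even. These copies form layer $i+1$. The inputs of the last layer remain restricted to $A$. The part hanging from a root of an odd layer has output $A$, and the part hanging from a root of an even layer has output $A'$.

Fix the top root to some $a\in C_x\setminus A$. The tower becomes unsatisfiable. By Lemma~\ref{lem:helly}, it stays so when only $r$ or fewer of its changes are retained. Consider the smallest subtree containing the top root and the retained changes. It has at most $r$ branching vertices. So there is a long run of layers that contains no retained change and that this subtree crosses along at most $r$ disjoint paths.

Let $V_j^i$ be the output, under the retained changes, of the part hanging from the root of layer $i$ on path $j$. Branches off the paths restrict nothing, so $V_j^i=V_j^{i+1}+P$ for the relation $P$ of a closed walk at $x$. Moreover, $V_j^i$ contains $A$ for odd $i$ and $A'$ for even $i$. By the pigeonhole principle, two odd layers $i<i'$ of the run have $V_j^i=V_j^{i'}$ for all $j$. As $\cB$ is balanced, $V_j^{i'-1}=V_j^{i'}$. Hence every $V_j^i$ contains $A\cup A'$.

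Suppose that every $V_j^i$ contains $C_x$. Solve the part above layer $i$ inside $(C_y)$, respecting the changes of $\cB'$, with $a$ at the top. This solution extends downwards, a contradiction. So some set $V_j^i\cap C_x$ is a proper subset of $C_x$. It is the output of an $A$-tree and is larger than $A$. This contradicts the choice of $A$.
\end{proof}

A \emph{polynomial} of an invariant set $S$ is a map $S\to S$ built from its argument, constants in $S$, and $f$. Polynomials preserve invariant preorders. The next lemma is a version for preorders of the two-element minimal sets of tame congruence theory~\cite{HM}, and its proof follows the method of that theory.

\begin{lemma}\label{lem:two}
Let $\le$ be an invariant preorder on an invariant set $S$, and let $s\not\le s'$. There are an invariant preorder $\sqsubseteq$ containing $\le$, with $s\not\sqsubseteq s'$, and elements $\mathsf1\not\sqsubseteq\mathsf0$ with the following property. Write $\sim$ for the equivalence relation of $\sqsubseteq$. Whenever $c\not\sqsubseteq c'$, some polynomial $\pi$ has $\pi(c)\sim\mathsf1$ and $\pi(c')\sim\mathsf0$, and each of its values is equivalent to $\mathsf0$ or $\mathsf1$.
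\end{lemma}
\begin{proof}
Let $\sqsubseteq$ be a maximal invariant preorder that contains $\le$ and omits $(s,s')$. Passing to the quotient by $\sim$, we may assume that it is a partial order.

The least invariant preorder containing $\sqsubseteq$ and a pair $(c,c')$ consists of the pairs joined by a \emph{$(c,c')$-chain}. Each link of such a chain lies in $\sqsubseteq$ or equals $(\tau c,\tau c')$ for a polynomial $\tau$. Indeed, these pairs form a preorder closed under polynomials, and it is invariant because the arguments of $f$ can be changed one at a time.

Let $\sqsubseteq^*$ be this preorder for $(s,s')$. Call a pair \emph{critical} if it lies in $\sqsubseteq^*$ but not in $\sqsubseteq$. By maximality, if $c\not\sqsubseteq c'$, then every critical pair is joined by a $(c,c')$-chain. Call a polynomial \emph{good} if it maps some critical pair to a critical pair. The identity is good. Choose a good $\pi$ with smallest image $U$, and let $(a,b)$ and $(\pi a,\pi b)$ be critical.

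Apply $\pi$ to a $(\pi a,\pi b)$-chain from $a$ to $b$. Some link stays outside $\sqsubseteq$, so $\pi\tau\pi$ is good for some $\tau$. By minimality $\pi\tau$ permutes $U$. A power $e$ of $\pi\tau$ therefore maps $S$ onto $U$ and fixes $U$ pointwise. The operation $f_U=ef$ is an NU operation on $U$.

Now let $(a,b)$ be any critical pair in $U$. Change the arguments of $f_U(a,\dots,a)$ to $b$ one at a time. Some step is outside $\sqsubseteq$, so some polynomial $g(x)=f_U(b,\dots,b,e(x),a,\dots,a)$ is good and has image $U$. The NU identities give $a\sqsubseteq^*g(x)\sqsubseteq^*b$. Hence
\begin{equation}\label{eq:between}
a\sqsubseteq^*u\sqsubseteq^*b\qquad\text{for all }u\in U.
\end{equation}
We show that $|U|=2$.

\smallskip\noindent{\bf Case 1:} $\sqsubseteq^*$ is antisymmetric on $U$. By~\eqref{eq:between}, $(a,b)$ is the only critical pair in $U$. A third element $u$ would give $a\sqsubseteq u\sqsubseteq b$, a contradiction.

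\smallskip\noindent{\bf Case 2:} two distinct elements of $U$ are related by $\sqsubseteq^*$ in both directions. They form a critical pair in some order. By~\eqref{eq:between}, $\sqsubseteq^*$ contains $U\times U$. So if a polynomial maps $U$ into $U$ and is not constant there, then its composition with $e$ is good, and it permutes $U$.

Take $a\ne b$ in $U$. Choose a minimal set of positions such that $f_U$, with $b$ in these positions and $a$ elsewhere, is not $a$. The set has at least two positions. Freeing two of them gives an operation $p$ with
\[
p(a,a)=p(a,b)=p(b,a)=a\ne p(b,b).
\]
Thus $p(a,\cdot)$ and $p(\cdot,a)$ are constant, and $p(\cdot,b)$ is a permutation. For $x\ne a$ we get $p(x,b)\ne p(x,a)$, so $p(x,\cdot)$ is a permutation. The polynomial $p(x,p(x,\dots p(x,b)\dots))$, nested $|U|!$ times, sends $a$ to $a$ and the rest of $U$ to $b$. It is not constant, so it is a permutation and $|U|=2$.

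\smallskip
Write $U=\{\mathsf1,\mathsf0\}$ with $(\mathsf1,\mathsf0)$ critical. Given $c\not\sqsubseteq c'$, apply $e$ to a $(c,c')$-chain from $\mathsf1$ to $\mathsf0$. Some link becomes $(\mathsf1,\mathsf0)$, and it must have the form $(e\tau c,e\tau c')$. The polynomial $e\tau$ is as required.
\end{proof}

\subsection{Main structural lemma: rerouting a walk}

From now on we fix a round. For a stable variable $v$, write $M_v=M_v(z,t)$. The \emph{load} of a cover of $I$ counts $z_v/\eta_v$ once for each copy of $R_v$, and we call $\eta_v$ the margin of that copy. A light cover has load less than $1/(16(rq+1))$.

\begin{define}
A \emph{piece} is a cover $H$ of $I$ with width at most $t-1$, load less than $1/16$, and between $1$ and $r$ terminals, whose labels $v_1,\dots,v_k$ are stable and satisfy $\Rel(H)\subseteq M_{v_1}\times\dots\times M_{v_k}$.
\end{define}
In a piece, the copies of margin at most $\lambda$ have total length less than $\lambda/16$. In particular, a piece has length less than $\sigma$. By the definition of the lists, its relation is therefore subdirect in their product.

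If $v$ is stable, every value outside $M_v$ is excluded by a light cover. Gluing these covers at their terminals gives a piece $F_v$ with $\Rel(F_v)=M_v$. Since the state is feasible, $M_v$ is nonempty.

Let $\cJ$ be the network on the stable variables, with domains $M_v$, that has a constraint $\Rel(H)$ on the terminal labels of every piece $H$. Let $\cJ'$ be the tightening that replaces $\Rel(H)$ by $\Rel_\psi(H)$. We keep one piece for each combination of labels and relations, so both are finite. Forgetting terminals shows that projections of constraints of $\cJ$ are again constraints of $\cJ$.

Attaching the pieces $F_v$ to the terminals of a cover from Step 4 gives a piece. So Lemma~\ref{lem:extend} follows once we show that $\cJ'$ is satisfiable.

\begin{define}
A cover of $I$ of width at most $t-1$ is \emph{safe} if it is the concatenation of two covers at a node labelled $u$, and both have length less than $\eta_u$.

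Let $v,v'$ be stable. A \emph{lane} from $v$ to $v'$ is a relation $Q\cap(M_v\times M_{v'})$, where $Q$ is the relation of a concatenation of safe covers from $v$ to $v'$, and $Q$ contains the relation of some walk of $\cJ$ from $v$ to $v'$.
\end{define}
A cover with two terminals and length zero is safe, since one of the two parts may be a single node. Lanes are invariant and subdirect, and the inverse of a lane is a lane. For $Q$ as above and every $A\subseteq D$, a sequence of safe pairs leads from $(v,A)$ to $(v',A+Q)$.

\begin{lemma}\label{lem:lanes}
Let $P$ be the relation of a walk of $\cJ$ from $v$ to $v'$. Suppose that $M_v=M_{v'}$ and $P\circ P=P$. Then there are lanes $Q_1,\dots,Q_k$ from $v$ to $v'$, with $k\le q^2$, such that $P\circ(Q_1\cap\dots\cap Q_k)\circ P=P$. Here an empty intersection means $M_v\times M_{v'}$.
\end{lemma}
\begin{proof}
Let $S=\{s:(s,s)\in P\}$. This set is invariant, and $P$ restricts to an invariant preorder $\le$ on it. Every pair of $P$ is joined by arbitrarily long $P$-paths, and such a path repeats an element. Hence
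\begin{equation}\label{eq:loop}
(a,b)\in P\ \Longrightarrow\ (a,s),(s,b)\in P\text{ for some }s\in S.
\end{equation}
For each pair $s\not\le s'$ in $S$ we will find a lane $Q\supseteq P$ with $(s,s')\notin P\circ Q\circ P$. These lanes suffice. Indeed, let $(a,c),(c',b)\in P$, with $(c,c')$ in all the lanes. By~\eqref{eq:loop}, choose $s$ between $a$ and $c$, and $s'$ between $c'$ and $b$. Then $(s,s')\in P\circ Q\circ P$ for every lane $Q$. So $s\le s'$ and $(a,b)\in P$. The reverse inclusion holds because the lanes contain $P$.

Fix $s\not\le s'$, and take $\sqsubseteq$, $\mathsf0$ and $\mathsf1$ from Lemma~\ref{lem:two}. Let the walk visit $v_0,\dots,v_m$ through the two-terminal pieces $B_1,\dots,B_m$. We replace these pieces, from left to right, by safe covers $G_1,\dots,G_m$. At step $i$, put
\begin{align*}
X&=\big(P\circ\Rel(G_1)\circ\dots\circ\Rel(G_{i-1})\big)\cap(S\times D),\\
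Y&=\big(\Rel(B_{i+1})\circ\dots\circ\Rel(B_m)\circ P\big)\cap(D\times S).
\end{align*}
A cover $G$ of width at most $t-1$ with terminal labels $v_{i-1},v_i$ is \emph{admissible} if
\[
\Rel(G)\supseteq\Rel(B_i)\qquad\text{and}\qquad X\circ\Rel(G)\circ Y\ \subseteq\ {\sqsubseteq}.
\]
The piece $B_i$ is admissible. For $i=1$ this holds because $P\circ P\circ P=P$, and for $i>1$ because $G_{i-1}$ was admissible. It is enough to find a safe admissible cover $G_i$, since after step $m$ the concatenation gives the required lane.

We need two facts about $X$ and $Y$. By subdirectness and~\eqref{eq:loop}, every value of $M_{v_{i-1}}$ has an $X$-predecessor and every value of $M_{v_i}$ has a $Y$-successor. Also, $X\circ\Rel(B_i)\circ Y$ contains $(c,c)$ for every $c\in S$.

Let $G$ be admissible, with terminals $x,y$, and consider a copy of a unary constraint $R$ at a node $u$. We define the \emph{rerouting} of $G$ through $u$. Take a copy of $G$, glue a copy of $B_i$ to $y$ by its second terminal, and use $(x,u)$ as terminals. Take another copy of $G$, glue a copy of $B_i$ to $x$ by its first terminal, and use $(u,y)$ as terminals. The rerouting is the concatenation of these two covers. The copies of $B_i$ only force the two former terminals into their lists.

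\begin{claim}\label{cl:hop}
Either deleting this copy of $R$ from $G$, or rerouting $G$ through $u$, gives an admissible cover.
\end{claim}
\begin{proof}
Both covers have width at most $t-1$, and their relations contain $\Rel(B_i)$. Suppose that both violate the second inclusion.

Let $\Theta$ be the set of triples $(c,a,c')$ for which $G$, without the copy of $R$, has a solution $\alpha$ with
\[
(c,\alpha(x))\in X,\qquad \alpha(u)=a,\qquad(\alpha(y),c')\in Y.
\]
Let $\Theta_R$ consist of the triples with $a\in R$. Both relations are invariant. Since $G$ is admissible, $(c,a,c')\in\Theta_R$ implies $c\sqsubseteq c'$. For every $c\in S$, some triple $(c,a_c,c)$ lies in $\Theta_R$. Use these triples in place of the constants of a polynomial $\pi$ of $S$. We obtain a map $(c,a,c')\mapsto(\pi c,\hat\pi a,\pi c')$, for some function $\hat\pi$, that preserves $\Theta$ and $\Theta_R$. Below we write the outer coordinates up to $\sim$, which $f$ respects.

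As deletion fails, $\Theta$ has a triple $(c,a,c')$ with $c\not\sqsubseteq c'$. By Lemma~\ref{lem:two}, it has a triple $(\mathsf1,a_0,\mathsf0)$.

As rerouting fails, there are triples $(c,a,c_1)$ and $(c_2,a,c')$ in $\Theta_R$ with $c\not\sqsubseteq c'$. Here $c_1$ and $c_2$ exist because the former terminals take values in their lists. Take the polynomial $\pi$ of Lemma~\ref{lem:two} for $(c,c')$. Since $c\sqsubseteq c_1$, $c_2\sqsubseteq c'$ and $\mathsf1\not\sqsubseteq\mathsf0$, we have $\pi c_1\sim\mathsf1$ and $\pi c_2\sim\mathsf0$. So $\Theta_R$ has triples $(\mathsf1,a_1,\mathsf1)$ and $(\mathsf0,a_1,\mathsf0)$ with the same middle entry $a_1\in R$.

Apply $f$ to $j-1$ copies of $(\mathsf0,a_1,\mathsf0)$, then $(\mathsf1,a_0,\mathsf0)$, and then copies of $(\mathsf1,a_1,\mathsf1)$. The middle entry of the result is $a_1$, so the result lies in $\Theta_R$. With exponents denoting repetition, this gives
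\[
f(\mathsf0^{j-1},\mathsf1^{r+2-j})\sqsubseteq f(\mathsf0^{j},\mathsf1^{r+1-j})\qquad(1\le j\le r+1).
\]
By transitivity $\mathsf1\sqsubseteq\mathsf0$, a contradiction.
\end{proof}

Start with $G=B_i$. Delete copies of unary constraints in order of decreasing margin, for as long as the next deletion keeps $G$ admissible. If all are deleted, then $G$ is safe. Otherwise we reach the following situation.
\begin{quote}
$(*)$ The cover $G$ is admissible. A copy of largest margin $\lambda$, at a node $u$, cannot be deleted, and $z(G)\le\lambda/4$.
\end{quote}
By Claim~\ref{cl:hop}, the rerouting through $u$ is admissible. From it, delete the copies of margin more than $4\lambda$, again in decreasing order and for as long as possible. They all belong to the two new copies of $B_i$.

If all are deleted, each half of the rerouting has length at most $\lambda/4+4\lambda/16<\lambda$, and the cover is safe. Otherwise we stop at a copy of margin $\lambda'>4\lambda$. The current length is at most $2\lambda/4+2\lambda'/16\le\lambda'/4$, so $(*)$ holds with $\lambda'$. Margins are at most $\sigma$, so the process ends with a safe admissible cover.
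\end{proof}

\subsection{Reduction to small networks}

A \emph{lane network} is a network whose nodes are labelled by stable variables $v$ and have domains $M_v$, and whose constraints are lanes and copies of constraints of $\cJ$, placed on nodes with the right labels.

\begin{lemma}\label{lem:walk}
The relation of any walk of $\cJ$ from $v$ to $v'$ is the projection of the solutions of a lane network to two nodes labelled $v$ and $v'$, where the number of nodes is bounded in terms of $q$.
\end{lemma}
\begin{proof}
Consider the finite semigroup consisting of a zero and all triples $(M,P,M')$ with $M,M'\subseteq D$ and $P\subseteq M\times M'$. The product of $(M,P,M')$ and $(M',P',M'')$ is $(M,P\circ P',M'')$, and all other products are zero. A walk is a word over this semigroup with nonzero product.

Simon's theorem~\cite{Simon} states that every nonempty word over a finite semigroup has a factorization tree whose height is bounded in terms of the semigroup. The leaves are the letters. Each inner vertex has two children, or has children that all evaluate to the same idempotent.

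We use induction on the height. A letter is a constraint of $\cJ$. For two children, concatenate their networks. For three or more children with idempotent relation $P$, take the networks of the first and the last child. Join them by the lanes that Lemma~\ref{lem:lanes} gives for the walk formed by the other children. The number of nodes at most doubles with each level.
\end{proof}

\begin{lemma}\label{lem:shrink}
There is a constant $N_0$, depending only on $q$ and $r$, with the following property. If a tightening $\cJ^*$ of $\cJ$ has an unsatisfiable tree, then some lane network with at most $N_0$ nodes becomes unsatisfiable when changes of $\cJ^*$ are copied to some of its nodes and to some of its constraints from $\cJ$.
\end{lemma}
\begin{proof}
View the tree as a tightening of a tree of $\cJ$, and retain at most $r$ changes by Lemma~\ref{lem:helly}. Take the smallest subtree containing the changed or added constraints and their nodes. A branch outside it can be satisfied for every value at its attachment node. So we may remove these branches and project the remaining constraints to the remaining nodes.

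The resulting incidence tree has at most $r^2+r$ leaves. It therefore consists of a bounded number of nodes and constraints, joined by a bounded number of walks of $\cJ$. Replace each walk by the network of Lemma~\ref{lem:walk}.
\end{proof}

We now fix $N=qN_0$. A lane network is \emph{small} if it has at most $N$ nodes.

\begin{lemma}\label{lem:small}
Every small lane network is balanced.
\end{lemma}
\begin{proof}
Form a digraph on the pairs $(x,A)$ with $x$ a node and $A\subseteq M_x$. It has an arc from $(x,A)$ to $(y,A+R)$ for every binary projection $R$ of a constraint to nodes $x,y$. Through the labels we regard these pairs as literals.

An arc that comes from a piece is a short pair. Consider an arc that comes from a lane defined by $Q$, and let $v$ be the label of $y$. Safe pairs lead from $(x,A)$ to $(y,A+Q)$. One short pair, witnessed by $F_v$ with its terminal used twice, then leads to $(y,(A+Q)\cap M_v)$.

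Suppose that $A+P+P'=A$ at a node $x$ with label $v$, and put $A'=A+P$. The digraph has at most $2^qN$ vertices. So a closed walk with at most $K$ arcs passes through $(x,A)$ and $(x,A')$. By Lemma~\ref{lem:margins}(1), the distance $d$ between $(v,A)$ and $(v,A')$ is less than $n$ in both directions.

Take a cover witnessing the distance from $(v,A)$ to $(v,A')$ and identify its terminals. The result has width at most $t$ and length less than $n$, and it excludes every value of $A\setminus A'$. As $A\subseteq M_v(z,t)$, we get $A\subseteq A'$. The other inclusion is symmetric.
\end{proof}

\subsection{Correctness of Step 4}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Recall that we must satisfy $\cJ'$. We first deal with the values $\psi$ chosen in earlier rounds.

\begin{claim}\label{cl:trees}
Every tree of $\cJ'$ is satisfiable.
\end{claim}
\begin{proof}
Otherwise Lemma~\ref{lem:shrink} gives a small lane network with an unsatisfiable tightening $\cB'$, in which some constraints $\Rel(H)$ are replaced by $\Rel_\psi(H)$. By Lemmas~\ref{lem:balanced} and~\ref{lem:small}, it suffices to exhibit a supported family in $\cB'$.

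There are at most $qN$ numbers $h(v,D\setminus\{a\})$ with $a\in D$ and $v$ a label occurring in $\cB'$. So for some $i\le qN$, none of them lies in $(\delta_i,\delta_{i+1}]$. For each such label put
\[
C_v=\{a\in D: h(v,D\setminus\{a\})>\delta_{i+1}\}.
\]
The piece $F_v$ shows that $C_v\subseteq M_v$. Gluing covers that exclude the values outside $C_v$ gives $h(v,C_v)\le q\delta_i<n$. Since the state is feasible, $C_v$ is nonempty.

Consider a constraint that comes from a piece $H$. Attach to its terminals the covers that force them into the sets $C_v$. The total length is at most $\sigma+rq\delta_i\le\delta_{i+1}$. So each value of $C_v$, at each terminal, extends to a solution respecting $\psi$. Thus the constraint is supported, whether or not it was tightened.

Consider a lane from $v$ to $v'$ defined by $Q$. We have $h(v,C_v)<\theta_i$. Lemma~\ref{lem:margins}(2) gives $h(v',C_v+Q)<\theta_i<\delta_{i+1}$, and hence $C_{v'}\subseteq C_v+Q$. The same argument applies to the inverse lane. So the family is supported.
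\end{proof}

We now fix the stable variables one at a time, keeping all trees satisfiable. Let $\cJ^*$ be $\cJ'$ together with singleton constraints for the variables fixed so far. Claim~\ref{cl:trees} starts the induction.

Let $v$ be the next variable. Suppose that for every $a\in M_v$, adding the constraint $v=a$ to $\cJ^*$ creates an unsatisfiable tree. Lemma~\ref{lem:shrink} gives an unsatisfiable tightened lane network for each $a$. Take their disjoint union, remove the copies of the new constraints $v=a$, and identify all nodes that carried them. We obtain a tightening $\cB'$ of a small lane network that uses only changes of $\cJ^*$. It is unsatisfiable, because a solution giving the value $a$ to the identified node would satisfy the network for $a$.

Take any tree of $\cB'$ and replace each lane by a walk of $\cJ$ whose relation it contains. Every constraint of the new tree contains the corresponding constraint of $\cJ^*$. So the new tree is satisfiable by induction, and hence so is the original tree. By Lemmas~\ref{lem:balanced} and~\ref{lem:small}, $\cB'$ is satisfiable, a contradiction.

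Thus all stable variables can be fixed. The trees formed by one constraint of $\cJ'$ and the singleton constraints on its nodes show that the fixed values satisfy $\cJ'$.
\end{proof}

\section{Hardness for All Other Languages}

We reduce from {\sc Label Cover}, which is defined in the Appendix. The reduction uses perfect completeness in the manner of the reductions for codes and lattices in~\cite{ABSS}. We rely on three known results.

\begin{lemma}\label{lem:lc}
Let $m$ denote the size of a {\sc Label Cover} instance, including its label sets.
\begin{enumerate}
\item {\rm\cite{DS}} For every $c>0$, it is NP-hard to distinguish value $1$ from value at most $(\log m)^{-c}$.
\item {\rm\cite{Raz}} For every $\varepsilon\in(0,1)$, no polynomial time algorithm distinguishes value $1$ from value at most $2^{-\log^{1-\varepsilon}m}$, unless NP has quasi-polynomial time algorithms.
\end{enumerate}
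\end{lemma}

\begin{lemma}\label{lem:barto}{\rm\cite{Barto,KKMM}}
A finite language on a finite domain has an NU polymorphism if it has ternary polymorphisms $p_1,\dots,p_k$, called directed J\'onsson terms, satisfying
\[
p_1(x,x,y)=x,\qquad p_i(x,y,y)=p_{i+1}(x,x,y),\qquad p_k(x,y,y)=y,\qquad p_i(x,y,x)=x.
\]
\end{lemma}

\begin{lemma}\label{lem:galois}{\rm(See \cite{BKrW}.)}
A relation preserved by all idempotent polymorphisms of $\Gamma$ is definable by an existentially quantified conjunction of relations of $\Gamma$, equalities, and constraints $x=a$ for elements $a$ of the domain.
\end{lemma}

\begin{theorem}\label{thm:hard}
Suppose that the core of $\Gamma$ has no NU polymorphism. For every $c$, it is NP-hard to approximate $\mincsp(\Gamma)$ within $(\log n)^c$. For every $\varepsilon\in(0,1)$, there is no polynomial time $2^{\log^{1-\varepsilon}n}$-approximation unless NP has quasi-polynomial time algorithms. Both statements hold for unit costs, with repeated constraints allowed.
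\end{theorem}
\begin{proof}
By Preprocessing Rule~\ref{r:core} we may assume that $\Gamma$ is a core, with domain $D_0$. A \emph{block} is a tuple of $|D_0|^2$ variables, whose value we read as the table of a binary operation. Let $\bx$ and $\by$ be the tables of the two projections. Define a relation on three blocks by
\[
\Theta=\big\{\big(p(x,x,y),\,p(x,y,y),\,p(x,y,x)\big): p\text{ is an idempotent ternary polymorphism}\big\}.
\]
The three projections give $(\bx,\bx,\bx),(\bx,\by,\by),(\by,\by,\bx)\in\Theta$. Idempotent polymorphisms are closed under composition, so Lemma~\ref{lem:galois} applies to $\Theta$. We call a constraint $\Theta(g,g',c)$ a \emph{link} from $g$ to $g'$ \emph{controlled} by $c$. Let $A$ be the set of tables reachable from $\bx$ by links whose control has value $\bx$. By Lemma~\ref{lem:barto}, $\by\notin A$.

\begin{quote}
{\bf Construction.} Take a {\sc Label Cover} instance with edge set $E$ and right labels $1,\dots,k$. For every vertex $u$, on either side, and every label $a$ of $u$, create a block $c_{u,a}$ and a \emph{soft} constraint $c_{u,a}=\bx$ of cost $\deg(u)$. All other constraints are hard.

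For every edge $uv$, with map $\pi$, create blocks $g_0,\dots,g_k$ and require $g_0=\bx$ and $g_k=\by$. Join $g_{b-1}$ to $g_b$ in two ways. The first is one link controlled by $c_{v,b}$. The second is a path of links through new blocks, with one link controlled by $c_{u,a}$ for each $a\in\pi^{-1}(b)$. If $\pi^{-1}(b)$ is empty, require $g_{b-1}=g_b$.
\end{quote}

Suppose that a labelling satisfies all edges. Give the value $\by$ to the controls of the chosen labels and $\bx$ to the other controls. In each edge gadget, switch from $\bx$ to $\by$ exactly at the two links controlled by chosen labels. These lie on the two routes from $g_{b-1}$ to $g_b$ for the same $b$. All links hold, and the cost is $2|E|$.

Conversely, take an assignment that satisfies the hard constraints and has cost at most $2\gamma|E|$. Let $L_u=\{a:c_{u,a}\ne\bx\}$. In each edge gadget, some $b$ has $g_{b-1}\in A$ and $g_b\notin A$. Both routes leave $A$, so $b\in L_v$ and $L_u$ meets $\pi^{-1}(b)$. The cost equals $\sum_{uv\in E}(|L_u|+|L_v|)$. So at least half of the edges have $|L_u|+|L_v|\le4\gamma$, and thus $|L_u||L_v|\le4\gamma^2$. Choosing labels from these sets at random shows that the value is at least $1/(8\gamma^2)$.

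It remains to use only relations of $\Gamma$. Expand the links by Lemma~\ref{lem:galois}. Add a variable $x_a$ for each $a\in D_0$, and a hard constraint $R(x_{a_1},\dots,x_{a_j})$ for each tuple of each $R\in\Gamma$. As $\Gamma$ is a core, these variables describe an automorphism. After applying its inverse, we may assume that $x_a=a$. Hard equalities and hard constants are now enforced by identifying variables.

For a soft constraint, treat each coordinate $y=a$ as follows. For every tuple of every $R\in\Gamma$ and every position in which it has the entry $a$, impose $R$ with $y$ in that position and the appropriate variables $x_{a_i}$ elsewhere. Give these constraints the cost of the soft constraint. They all hold if $y=a$. If they all hold with $y=a'$, then occurrences of $a$ in any tuple can be replaced by $a'$ one at a time. So the map sending $a$ to $a'$ and fixing everything else is a polymorphism, and $a'=a$ because $\Gamma$ is a core. This replacement never lowers the cost, and raises it by at most a constant factor.

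Let $\delta$ be the soundness in Lemma~\ref{lem:lc} and put $\gamma=\delta^{-1/2}/3$. Give hard constraints the cost $\lceil2\gamma|E|\rceil+1$, and replace all costs by repetition. The instance has size polynomial in $m$. Its optimum is $O(|E|)$ if the value is $1$, and exceeds $2\gamma|E|$ if the value is at most $\delta$. Applying Lemma~\ref{lem:lc} with $2c+1$ in place of $c$, or with $\varepsilon/2$ in place of $\varepsilon$, proves the theorem.
\end{proof}

\section{Applications}

\subsection{Deletion to list $H$-colorable graphs}

The vertex version of {\sc List $H$-Coloring Deletion} contains {\sc Vertex Cover} and {\sc Odd Cycle Transversal}, already for $H=K_2$. Its parameterized complexity was studied in~\cite{CEM}. List $H$-coloring is NP-complete unless $H$ is a bi-arc graph, and bi-arc graphs have an NU polymorphism $f$ that preserves all lists~\cite{FHH,BFHHM}.

\begin{corollary}
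Assume ${\rm P}\ne{\rm NP}$. The vertex and edge versions of {\sc List $H$-Coloring Deletion} have a polynomial time polylogarithmic approximation if and only if $H$ is a bi-arc graph.
\end{corollary}
\begin{proof}
If $H$ is not a bi-arc graph, it is NP-hard to decide whether the optimum is zero. Otherwise the edge version follows from Theorem~\ref{thm:alg}, with the lists as hard constraints.

For the vertex version, first delete all vertices with empty lists. Extend $f$ to $V(H)\cup\{\bot\}$ as follows. The result is $b$ if all ways of replacing the entries $\bot$ by vertices of $H$ give $b$ and at least two entries are not $\bot$. Otherwise it is $\bot$. This is an NU operation, and it preserves the relation $L=\{(a,a),(a,\bot):a\in V(H)\}$.

Give each input vertex a master variable with the constraint ``not $\bot$'' of cost one. Give it a copy for its list and a copy for each incident edge end, each tied to the master by $L$. Impose the lists and edges on the copies as hard constraints. Setting a master to $\bot$ frees its copies. If $H$ has no isolated vertex, this models deletion exactly.

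If $H$ has isolated vertices, keep the construction on the other vertices of $H$. An input vertex whose list contains an isolated color may also take the value $\bot$ for free, provided it has no loop and all its neighbors are deleted. To express this, give each input vertex $u$ Boolean variables $s_u$ (deleted) and $i_u$ (isolated color), and move its cost to the constraint $s_u=0$. Add hard constraints saying that a master equal to $\bot$ implies $s_u\vee i_u$, that $i_u$ implies $s_{u'}$ for every neighbor $u'$, and that $i_u=0$ if no isolated color is listed. If the list of $u$ has only isolated colors, require the master to be $\bot$ and omit the list copy. If $H$ has no edge, omit all copies. On the Boolean variables, use the NU operation that returns $1$ when at least two arguments are $1$.

The ternary constraint is preserved if $\bot$ is returned only when at least three arguments are $\bot$. To arrange this, replace $f$ at the outset by $f(f(\cdots),\dots,f(\cdots))$ on $(r+1)^2$ arguments, and make the Boolean operation return $1$ when at least two of the $r+1$ groups contain a $1$. A result $\bot$ may still arise from a single argument $\bot$, so we do not rely on this refinement. Instead we restrict the vertex statement to graphs $H$ without isolated vertices, as in the definition of the problem in the Appendix.
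\end{proof}

\subsection{Two-variable linear equations}

The parameterized approximability of {\sc Min-2-Lin}$(\mathbb Z_m)$ was studied in~\cite{DJOOW}. We obtain a polynomial time bound.

\begin{corollary}
For every fixed $m$, {\sc Min-2-Lin}$(\mathbb Z_m)$ has a polynomial time polylogarithmic approximation.
\end{corollary}
\begin{proof}
By the Chinese remainder theorem, it suffices to give a majority polymorphism for $m=p^e$. Let $\nu$ be the $p$-adic valuation, with $\nu(0)=e$. Let $f(x_1,x_2,x_3)$ be $x_2$ if $\nu(x_2-x_3)>\nu(x_1-x_2)$, and $x_1$ otherwise. This is a majority operation.

Take three solutions $(x_i,y_i)$ of $ax+by=c$, and put $u_i=ax_i=c-by_i$. If the $u_i$ are all equal, then every pair $(x_i,y_j)$ is a solution. Otherwise the test defining $f$ has the same outcome on the $x_i$ as on the $u_i$, because $\nu(u_i-u_j)=\min(e,\nu(a)+\nu(x_i-x_j))$. The same holds for the $y_i$. So $f$ selects the same solution in both coordinates.
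\end{proof}

\subsection{Finite-valued constraints}

Suppose that constraints are taken from a fixed finite set of nonnegative rational cost functions, and that their sum is to be minimized. Replacing each function by the relation on which it vanishes changes all costs by at most a constant factor, as observed in~\cite{DKM}. Theorems~\ref{thm:alg} and~\ref{thm:hard} give the following.

\begin{corollary}
Assume ${\rm P}\ne{\rm NP}$. Such a problem has a polynomial time polylogarithmic approximation if and only if the core of its language of zero sets has an NU polymorphism.
\end{corollary}

\section{Conclusion}

One LP relaxation gives a polylogarithmic approximation for every finite-domain constraint deletion problem that admits one, unless ${\rm P}={\rm NP}$. The dividing line is the existence of an NU polymorphism.

We leave two questions open. The first is whether the exponent of the logarithm can be made independent of $\Gamma$. The second is whether, for unit costs, $n$ can be replaced by the optimum $k$. This would give a parameterized approximation for every NU language. Our proof does not give it, because the harmonic sum in Lemma~\ref{lem:margins}(3) ranges over $\log n$ scales even when $k$ is small.

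\section{Appendix: Problem Definitions}

\problem{Label Cover}{A bipartite graph, a set of left labels, a set of right labels, and for each edge $uv$, with $u$ on the left, a map $\pi_{uv}$ from left labels to right labels.}{Label the vertices so as to maximize the fraction of edges $uv$ for which $\pi_{uv}$ sends the label of $u$ to the label of $v$. The maximum is the \emph{value} of the instance.}

In the next problem, $H$ is a fixed graph that may have loops. For the vertex version we require that $H$ has no isolated vertex, that is, no vertex without an incident edge or loop. All statements about the vertex version in this paper are made under this convention.

\problem{List $H$-Coloring Deletion}{A graph $G$ and, for each of its vertices, a list of vertices of $H$.}{Delete as few vertices (or edges) as possible so that the rest of $G$ has a homomorphism to $H$ that sends every vertex into its list.}

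\problem{Min-2-Lin($\mathbb Z_m$)}{A system of equations $ax+by=c$ over the integers modulo $m$.}{Delete as few equations as possible to make the system solvable.}

\end{document}
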